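\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\def\Proof{\medskip\noindent{\bf Proof: }}
\def\qed{\hfill$\square$\medskip}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\bP{\mathbf{P}}
\def\kk{\Bbbk}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cX{\mathcal{X}}
\def\cZ{\mathcal{Z}}
\def\sD{\mathsf{D}}
\def\rKh{\widetilde{Kh}}
\def\ra{\rightarrow}
\def\eps{\epsilon}

\title[Khovanov spectra and matroid Schubert varieties]{Khovanov spectra, coherent sheaves and matroid Schubert varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

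\begin{document}

\maketitle

\section{Introduction}

Khovanov homology \cite{kh} is computed from a cube of resolutions. So is its stable homotopy refinement, which Lipshitz and Sarkar \cite{ls} constructed from a flow category, and Hu, Kriz and Kriz \cite{hkk} from a lift of Khovanov's field theory to finite sets. (The constructions are compared in \cite{lls1}.) A cube belongs to a single diagram. It doubles when a crossing is added, and one of its directions is reversed when a crossing is switched. Outside of alternating links and special families, it is hard to read from it even the approximate size of the answer.

In this paper, we describe a geometric object which stays fixed when crossings are switched or full twists are added. It is a sheaf on a projective variety attached to the Tait graph, and those operations merely tensor it with line bundles.

Let $G$ be a connected plane graph with vertex set $V$ and edge set $E$, and put $g=|E|-|V|+1$. For $n\in\Z^E$, replace each vertex by a disk and each edge $c$ by a band with $n_c$ half twists, and let $L(n)$ be the boundary of the resulting surface. Every link arises in this way, even with all $n_c=\pm1$. Orient the edges, and let
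$$\cZ=H_1(G)\subset \A^E$$
be the cycle space. Its closure
$$Y\subset \bP=(\PP^1)^E$$
is a projective variety of dimension $g$, called a {\em matroid Schubert variety} \cite{ab,hw}. Each $k\in\Z^E$ gives a line bundle $\cO(k)$ on $\bP$. We let $\mathbb{G}_m$ act so that the affine coordinates $v_c$ have weight $2$.

We index reduced Khovanov homology as $\rKh^{i,w}$. Up to shifts fixed in \ref{sgrad}, $w$ is half of the quantum degree, and $i$ is the $\delta$-grading, which we call the {\em diagonal}. Our main result is the following.

\begin{theorem}\label{tmain}
For each $\eps\in\{0,1\}^E$ there is a $\mathbb{G}_m$-equivariant coherent sheaf $\cK_\eps$ on $\bP$, defined and flat over $\Z$, with these properties.
\begin{enumerate}
\item For every $k\in\Z^E$ and every commutative ring $R$,
$$\rKh^{i,w}(L(2k+\eps);R)\cong H^i(\bP,\cK_\eps(k)\otimes R)_w,$$
where the subscript denotes the part of weight $w$.
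\item Over every field, $\cK_\eps$ is a maximal Cohen-Macaulay sheaf of rank $2^g$ on $Y$.
\item Over every field, its restriction to $\cZ$ is free, with $\binom{g}{j}$ generators of weight $j$. This restriction is the explicit quotient \eqref{eN} of a Clifford module.
\end{enumerate}
\end{theorem}

\noindent
{\bf Comments:} 1. Taking $\eps=(1,\dots,1)$ and $k\in\{0,-1\}^E$, we see that all the links with a given shadow are governed by one sheaf. The $\delta$-grading becomes the degree in sheaf cohomology.

2. A {\em complex} of sheaves satisfying (1) can be obtained formally from the case of a single twist region. The substance of the theorem is that this complex is a single sheaf, that it is Cohen-Macaulay, and that its support can be identified. The sheaf depends on $G$; we are not defining a new link invariant.

\vspace{3mm}
The construction lifts to stable homotopy theory. Let $M(L)$ be the unreduced Khovanov spectrum, graded by quantum degree, in the version whose homology is Khovanov homology. Sheaves of spectra on $\bP$, their twists and their global sections $\Gamma$ are defined in Section \ref{sline}.

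\begin{theorem}\label{tspec}
There is a sheaf of graded spectra $\cX_\eps$ on $\bP$ such that, up to a shift of gradings,
$$M(L(2k+\eps))\simeq\Gamma(\cX_\eps(k))\quad\text{for all }k\in\Z^E.$$
The chain complex of $\cX_\eps$ is equivalent to a two-term complex $\cK_\eps\ra\cK_\eps$.
\end{theorem}

In particular, the Khovanov spectrum of any link is a finite homotopy limit of Khovanov spectra of alternating links (Corollary \ref{calt}).

The main application is to highly twisted links, with no restriction on the graph or on the signs of the twists. To leading order, their Khovanov homology is the cohomology of a line bundle on $Y$, tensored with that of a $g$-torus. Fix a field $\kk$ of coefficients, and put
$$h^i_w(k)=\dim H^i(Y,\cO(k))_w,\qquad h^i(k)=\sum_w h^i_w(k),\qquad |k|=\sum_c|k_c|.$$

\begin{theorem}\label{tasym}
Let $g\geq1$. There is a constant $C=C(G,\kk)$ such that for all $k$ and $\eps$,
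$$\sum_{i,w}\dim\rKh^{i,w}(L(2k+\eps))\,r^is^w=(1+s)^g\sum_{i,w}h^i_w(k)\,r^is^w+\rho(r,s),$$
where the absolute values of the coefficients of $\rho$ add up to at most $C(1+|k|)^{g-1}$. If $\kk$ has characteristic $\neq2$, then the $i$'th diagonal of the unreduced homology has dimension
$$2^{g-1}\bigl(h^i(k)+h^{i-1}(k)\bigr),$$
with an error obeying the same bound.
\end{theorem}

The main term has order $|k|^g$ in general, since the Euler characteristic of $\cO_Y(k)$ is a polynomial of degree $g$. It depends only on the matroid of $G$, and not on the embedding in the plane or on $\eps$. We do not have a closed formula for $h^i(k)$ in general. Also, the estimate is too coarse to decide exact questions such as the mutation invariance of rational Khovanov homology.

The Cohen-Macaulay property does give exact non-vanishing results. Call $F\subseteq E$ {\em cyclic} if it is a (possibly empty) union of circuits. Write $b_1(F)$ for the first Betti number of the subgraph $F$, and $n_F=\sum_{c\in F}n_c$.

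\begin{theorem}\label{twidth}
There is a constant $C=C(G,\kk)$ with the following property. Let $n\in\Z^E$, and let $F$ be cyclic.
\begin{enumerate}
\item If $n_{F'}\geq n_F+C$ for all other cyclic sets $F'$, then $\rKh(L(n))$ is non-zero on the diagonal $b_1(F)$.
\item If $n_{F'}\leq n_F-C$ for all other cyclic sets $F'$, then $\rKh(L(n))$ is non-zero on the diagonal $g-b_1(F)$.
\end{enumerate}
\end{theorem}

For all $n$ outside a bounded neighborhood of finitely many hyperplanes, there are sets $F_{min}$ and $F_{max}$ satisfying (1) and (2). The reduced Khovanov width is at most the Turaev genus plus one \cite{cks}. Therefore, the Turaev genus of $L(n)$ is then at least
$$|g-b_1(F_{min})-b_1(F_{max})|.$$
No adequacy hypothesis is involved.

\vspace{3mm}
Several of the ingredients are known. The projective line attached to the full twist on two strands appears, for Soergel bimodules, in the work of Gorsky, Negu\c{t} and Rasmussen \cite{gnr}. The two maps which define it are the eigenmaps of Elias and Hogancamp \cite{eh}; see also \cite{hog}. Its two affine charts correspond to the projectors of Cooper and Krushkal \cite{coop} and of Rozansky \cite{roz}. Spectral projectors were studied by Willis \cite{willis} and by Stoffregen and Willis \cite{sw}. Twisting at several sites was considered by Champanerkar and Kofman \cite{ck2} for the Jones polynomial, and by C.\,R.\,S. Lee \cite{clee} for stable Khovanov homology. Cautis and Kamnitzer \cite{ckam} gave an earlier description of Khovanov homology by coherent sheaves. Theirs uses different varieties, and crossings act by integral transforms rather than by line bundles. The one global input from knot theory which we need is the thinness of alternating links \cite{lee,ck,wehrli}. As far as we know, the connection with matroid Schubert varieties, the Cohen-Macaulay property and their consequences above are new.

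\vspace{3mm}
Here is the plan of the paper. Section \ref{sline} sets up sheaves on the projective line in a form which makes sense for spectra. In Section \ref{stwist}, we construct the sheaf of a twist region. In Section \ref{sgraph}, we glue these sheaves along a plane graph. Theorems \ref{tmain} and \ref{tspec} are proved in Section \ref{sproof}, and Theorems \ref{tasym} and \ref{twidth} in Section \ref{sapp}.

\section{Projective lines in stable categories}\label{sline}

Complexes are bigraded by a cohomological degree $t$ and a quantum degree $q$, and differentials have bidegree $(1,0)$. The shift $\{m\}$ raises $q$ by $m$. A {\em graded spectrum} is a family of spectra indexed by $q$. Its chains form a bigraded complex, in which $t$ is the negative of the dimension. We write $\lambda$ for the sphere of bidegree $(2,4)$, and also for the operation of tensoring with it.

A {\em linear category} will mean a stable presentable $\infty$-category tensored over graded spectra. {\em Linear functors} preserve colimits and the tensoring. The examples we need are the graded modules over a graded spectral category, and the derived category of a graded ring.

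\subsection{Definition:}\label{dsheaf}
A {\em sheaf on the line} in a linear category $\cC$ is a quadruple $\cF=(\cF_0,\cF_1,\mu_0,\mu_1)$, consisting of two objects of $\cC$ and two maps
$$\mu_0:\cF_0\ra\cF_1,\qquad \mu_1:\lambda\cF_0\ra\cF_1.$$
Its object of {\em global sections} is $\Gamma\cF=\cF_0$. Its {\em twist} is $\cF(1)=(\cF_1,\cF_2,\mu_0',\mu_1')$, defined by the pushout
\begin{equation}\label{epush}
\begin{array}{ccc}
\lambda\cF_0&\xrightarrow{\ \lambda\mu_0\ }&\lambda\cF_1\\[1ex]
{\scriptstyle\mu_1}\big\downarrow&&\big\downarrow{\scriptstyle\mu_1'}\\[1ex]
\cF_1&\xrightarrow{\ \mu_0'\ }&\cF_2.
\end{array}
\end{equation}
In a stable category, pushouts and pullbacks coincide. Twisting is therefore invertible, with inverse given by a pullback, and $\cF(k)$ is defined for all $k\in\Z$.

Sheaves on the line again form a linear category. Iterating the definition once for each element of $E$, we obtain {\em sheaves on $\bP=(\PP^1)^E$}, with twists indexed by $\Z^E$ and a global sections functor $\Gamma$.

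Suppose that $\sD:\cC^E\ra\cC'$ is linear in each variable, and that $\cF^c$, $c\in E$, are sheaves on the line in $\cC$. Applying $\sD$ to these diagrams gives a sheaf $\sD(\cF^c)$ on $\bP$ in $\cC'$. Since $\sD$ preserves the squares \eqref{epush} in each variable,
\begin{equation}\label{ekun}
\Gamma\bigl(\sD(\cF^c)(k)\bigr)\simeq\sD\bigl(\Gamma\cF^c(k_c)\bigr).
\end{equation}

\subsection{The algebraic case}\label{salg}
For modules over a graded ring, Definition \ref{dsheaf} is Beilinson's description \cite{beil} of sheaves on $\PP^1$. Let $z_0,z_1$ be homogeneous coordinates of bidegrees $(0,0)$ and $(2,4)$, and put $v=z_1/z_0$. A complex $\cE$ of quasi-coherent sheaves of modules on $\PP^1$ gives the quadruple
$$(R\Gamma\cE,\ R\Gamma\cE(1),\ z_0,\ z_1).$$
The functor $R\Gamma$ takes the Euler sequence
\begin{equation}\label{eeuler}
0\ra\lambda\cE\ra\lambda\cE(1)\oplus\cE(1)\ra\cE(2)\ra0
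\end{equation}
to the square \eqref{epush}. Hence, the two notions of twisting agree. Conversely, a quadruple $\cF$ comes from the complex
\begin{equation}\label{econe}
Cone\bigl(\mu_1z_0-\mu_0z_1:\ \lambda\cF_0\otimes\cO(-2)\ra\cF_1\otimes\cO(-1)\bigr).
\end{equation}
The same holds for $\bP$, one factor at a time. By the {\em chain complex} of a sheaf of spectra, we mean the complex of sheaves corresponding in this way to its diagram of chains.

\section{A special example: The sheaf of a twist region}\label{stwist}

\subsection{Tangles with four ends}
Let $A=\Z[x]/(x^2)$ be Khovanov's Frobenius algebra, with $q(1)=1$ and $q(x)=-1$. Let $\cB_\Z$ be the derived category of graded modules over the arc ring on four points \cite{kh2,bn}. There are two indecomposable projectives: $I$, the pair of vertical arcs, and $e$, the cup above a cap. The endomorphism ring of either is $A\otimes A=\Z[x,y]/(x^2,y^2)$, where $x$ and $y$ are the dots on the two arcs. The groups $Hom(I,e)$ and $Hom(e,I)$ are copies of $A$, each generated by a saddle $\sigma$ of degree $-1$, and
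$$\sigma\sigma=x+y,\qquad (x-y)\sigma=0=\sigma(x-y).$$

We use the following results of Lawson, Lipshitz and Sarkar, with both of their gradings negated. For the first see \cite{lls2}, and for the second see \cite{lls3}, Section 4.
\begin{enumerate}
\item[(a)] The arc ring lifts to a graded spectral category. A tangle diagram $T$ with four ends has a module $M(T)$ over it, which is a finite iterated cone of the modules of its resolutions. The chain complex of $M(T)$ is the Khovanov complex of $T$. Reidemeister moves preserve $M(T)$ up to equivalence and a shift of gradings.
\item[(b)] Let $\sD$ be a tangle diagram in a disk with holes, having four ends at each hole and either four or no ends on the outer circle. It has a multi-module, whose derived tensor product with modules $M(T_c)$, one for each hole, is equivalent to the module (or spectrum) of the glued diagram. This is compatible with taking chains.
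\end{enumerate}
Let $\cB_S$ be the category of graded modules in (a). Its two representable objects lift $I$ and $e$. The module of a crossingless tangle is a wedge of shifts of these, since its chain complex is the corresponding sum of projectives. Thus $M(T)$ is a finite cell module. By (b), a diagram with holes gives a functor which is linear in each variable. We denote vertical composition of tangles by a dot.

\subsection{Twist complexes}
Let $\Theta_n$ be the object of $\cB_S$ or $\cB_\Z$ given by $n$ half twists of two vertical strands. We normalize the gradings by $\Theta_m\cdot\Theta_n\simeq\Theta_{m+n}$ and
$$\Theta_1=\bigl(\underline{e\{1\}}\xrightarrow{\sigma}I\{2\}\bigr),\qquad
\Theta_{-1}=\bigl(I\{-2\}\xrightarrow{\sigma}\underline{e\{-1\}}\bigr),$$
where the underlined terms have $t=0$. From $e\cdot e=e\{1\}\oplus e\{-1\}$ we get
\begin{equation}\label{eabsorb}
e\cdot\Theta_n\simeq e\quad\text{for all } n.
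\end{equation}
We will use the familiar minimal complexes $\Theta_0=I$ and
\begin{align*}
\Theta_2&=\bigl(\underline{e\{1\}}\xrightarrow{x-y}e\{3\}\xrightarrow{\sigma}I\{4\}\bigr),\\
\Theta_3&=\bigl(\underline{e\{1\}}\xrightarrow{x+y}e\{3\}\xrightarrow{x-y}e\{5\}\xrightarrow{\sigma}I\{6\}\bigr).
\end{align*}
For $\eps=0,1$, there are chain maps
$$\alpha:\lambda\Theta_\eps\ra\Theta_{\eps+2},\qquad\beta:\Theta_\eps\ra\Theta_{\eps+2}.$$
The map $\alpha$ is the inclusion of the terms with $t\geq2$. The map $\beta$ is $\sigma$ on the term $I$, and for $\eps=1$ it is the identity on the term $e\{1\}$.

\begin{lemma}\label{lhom}
In $\cB_S$ and in $\cB_\Z$, the groups $[\Theta_n,\Theta_{n+2}]$ and $[\lambda\Theta_n,\Theta_{n+2}]$ are infinite cyclic, and taking chains identifies the groups for $\cB_S$ with those for $\cB_\Z$. For $n=0,1$, they are generated by $\beta$ and $\alpha$, respectively.
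\end{lemma}

\Proof
Composition with $\Theta_n$ is an autoequivalence of $\cB_\Z$, so the homology of $RHom(\Theta_n,\Theta_{n+2})$ does not depend on $n$. For $n=0$, this complex is
$$A\xrightarrow{0}A\xrightarrow{\Delta}A\otimes A,$$
where $\Delta$ is the coproduct. Its homology is free on four classes, of bidegrees $(0,0)$, $(0,-2)$, $(2,4)$ and $(2,2)$. The first is $\beta$ and the third is $\alpha$. For $n=1$, the maps $\alpha$ and $\beta$ each have an identity component, while the differentials have none. Hence, they are not divisible by any prime, and they generate.

Since $\Theta_n$ is a finite cell module in $\cB_S$, the chains of the spectrum of maps $\Theta_n\ra\Theta_{n+2}$ form the complex just considered. The four classes have distinct quantum degrees. In quantum degrees $0$ and $4$, this finite spectrum is therefore a sphere, and the Hurewicz theorem applies.
\qed

From now on, $\alpha$ and $\beta$ also denote the lifts of these maps to $\cB_S$.

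\begin{lemma}\label{lsquare}
For every $n\in\Z$, there is a pushout square in $\cB_S$, and in $\cB_\Z$,
$$\begin{array}{ccc}
\lambda\Theta_n&\longrightarrow&\lambda\Theta_{n+2}\\[1ex]
\big\downarrow&&\big\downarrow\\[1ex]
\Theta_{n+2}&\longrightarrow&\Theta_{n+4}
\end{array}$$
all of whose maps are generators of the groups in Lemma \ref{lhom}.
\end{lemma}

\Proof
Apply the functor of two variables $(T,T')\mapsto T\cdot\Theta_n\cdot T'$ to $\alpha:\lambda\Theta_0\ra\Theta_2$ and $\beta:\Theta_0\ra\Theta_2$. This gives a commutative square of the required shape. On chains, each of its maps is the image of $\alpha$ or $\beta$ under an autoequivalence, so it is a generator.

The total cofiber of the square is $Cone(\alpha)\cdot\Theta_n\cdot Cone(\beta)$. It is enough to show that it vanishes on chains. There, $Cone(\alpha)\simeq(e\{1\}\ra e\{3\})$. By \eqref{eabsorb}, it remains to check that $e\cdot Cone(\beta)\simeq0$. This complex has the form
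$$e\cdot I\ra e\cdot e\ra e\cdot e\ra e\cdot I.$$
On the lower arc and the closed circle, it is the sequence
$$0\ra A\xrightarrow{\Delta}A\otimes A\xrightarrow{x\otimes1-1\otimes x}A\otimes A\xrightarrow{\text{product}}A\ra0.$$
This is an exact sequence of free modules over the copy of $A$ belonging to the lower arc, so it is contractible.
\qed

\begin{proposition}\label{ptwist}
For $\eps=0,1$, let $\cP_\eps=(\Theta_\eps,\Theta_{\eps+2},\beta,\alpha)$. Then, in $\cB_S$ and in $\cB_\Z$,
$$\Gamma\cP_\eps(k)\simeq\Theta_{2k+\eps}\quad\text{for all }k\in\Z.$$
\end{proposition}

\Proof
Say that a sheaf has {\em type $n$} if it is equivalent to a quadruple $(\Theta_n,\Theta_{n+2},\mu_0,\mu_1)$ in which $\mu_0$ and $\mu_1$ are generators. Generators are unique up to sign. In the square of Lemma \ref{lsquare}, we may apply the automorphisms $\pm1$ at the upper right and lower left corners. In this way, we may prescribe the signs of the two maps leaving the initial corner, or else those of the two maps entering the final corner. Comparing with \eqref{epush}, we see that twisting takes type $n$ to type $n+2$, and its inverse takes type $n+2$ to type $n$.
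\qed

In $\cB_\Z$, we identify $\cP_\eps$ with the complex \eqref{econe}. Over the affine line with coordinate $v$, it is very simple. Consider the $\Z/2$-graded module $\Z[v]\langle1,\theta\rangle$, where $\theta$ has bidegree $(1,2)$. We also write $\theta$ for the operator $1\mapsto\theta\mapsto0$, and $\theta^*$ for the operator $\theta\mapsto1\mapsto0$. Put
$$\gamma'=\theta+v\theta^*,\qquad\gamma''=(-1)^\eps(v\theta^*-\theta).$$
Then
\begin{equation}\label{ecliff}
(\gamma')^2=v,\qquad(\gamma'')^2=-v,\qquad\gamma'\gamma''+\gamma''\gamma'=0.
\end{equation}

\begin{lemma}\label{lchart}
The restriction of $\cP_\eps$ to $\A^1$ is homotopy equivalent, over $\Z[v]$, to $e\{1\}\otimes\Z[v]\langle1,\theta\rangle$ with differential $x\gamma'+y\gamma''$.
\end{lemma}

\Proof
The restriction is the cone of $\alpha-v\beta:\lambda\Theta_\eps[v]\ra\Theta_{\eps+2}[v]$. Disregarding differentials, this map is a split injection, and the first two terms $e\{1\}[v]\oplus e\{3\}[v]$ of the target form a complement. So the cone is equivalent to the cokernel. The differential from the first term to the second is $x-(-1)^\eps y$.

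The differential out of the second term lands in the image of $\alpha$, and $\alpha=v\beta$ in the cokernel. For $\eps=0$ it thus becomes $v\sigma\sigma=v(x+y)$, and for $\eps=1$ it becomes $v(x-y)$. These are the entries of $x\gamma'+y\gamma''$.
\qed

\section{The sheaf of a plane graph, and its stable homotopy realization}\label{sgraph}

\subsection{Gluing}
Take the boundary of a regular neighborhood of $G$, and cut a hole in the plane at the midpoint of each edge. This is a diagram $\sD$ with holes indexed by $E$. We position the holes so that inserting $I$ restores the band of an edge, and inserting $e$ cuts it. In the latter case, the dot $x$ lies at the tail of the edge and the dot $y$ at its head. Inserting $\Theta_{n_c}$ in the hole $c$, for each $c$, produces the Khovanov spectrum or complex of $L(n)$, up to an overall shift. We use this to fix the gradings.

Choose a vertex $o$, and a base point on the boundary of its disk, outside the holes. Let $x_o$ be the dot at the base point. On complexes of projectives, the reduced version of the gluing functor is
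$$\widetilde\sD=(\sD/x_o\sD)\{-1\}.$$

\subsection{Gradings}\label{sgrad}
In the complexes $\Theta_n$, the object $e$ occurs with odd shifts and $I$ with even shifts. If we insert $I$ at the edges of a subset $H\subseteq E$ and $e$ elsewhere, the number of circles is congruent to $|V|+|H|$ modulo $2$. It follows that $q\equiv g\bmod2$ in the reduced complex. We put
$$w=\frac{q-g}{2},\qquad i=t-w.$$
The differential raises $i$ by $1$ and preserves $w$. The shift $\lambda$ and the coordinate $v$ have $(i,w)=(0,2)$. This is the reason for using the $\delta$-grading: in it, $\bP$ is an ordinary scheme with a $\mathbb{G}_m$-action.

The unreduced complex contains a copy $x_o\sD$ of the reduced one, and the quotient is a second copy. We number the unreduced diagonals so that diagonal $i$ of the quotient lies on diagonal $i$. Diagonal $i$ of the subcomplex then lies on diagonal $i+1$.

\subsection{Construction:}\label{scon}
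Fix $\eps\in\{0,1\}^E$. Inserting the sheaves $\cP_{\eps_c}$ in the holes, each with its own copy of $\PP^1$, we define
$$\cX_\eps=\sD(\cP_{\eps_c})\ \text{ over the sphere},\qquad
\cK^\bullet_\eps=\widetilde\sD(\cP_{\eps_c})\ \text{ over }\Z.$$
By \eqref{econe}, $\cK_\eps^\bullet$ is a bounded complex of finite sums of equivariant line bundles on $\bP$, with cohomological degree $i$.

\begin{proposition}\label{psec}
For all $k\in\Z^E$, we have $\Gamma(\cX_\eps(k))\simeq M(L(2k+\eps))$, and $R\Gamma(\bP,\cK^\bullet_\eps(k))$ is equivalent to the reduced Khovanov complex of $L(2k+\eps)$.
\end{proposition}

\Proof
The first statement follows from \eqref{ekun} and Proposition \ref{ptwist}. For the second, use \v{C}ech complexes for the standard covers. The \v{C}ech complex of $\cK_\eps^\bullet(k)$ is $\widetilde\sD$ applied to those of the $\cP_{\eps_c}(k_c)$. Each of the latter is built in finitely many steps from direct sums of shifted projectives. By Proposition \ref{ptwist}, it is therefore homotopy equivalent to $\Theta_{2k_c+\eps_c}$, and $\widetilde\sD$ preserves homotopy equivalences.
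\qed

\subsection{The affine chart}\label{saff}
Let
$$S=\bigotimes_{c\in E}\Z[v_c]\langle1,\theta_c\rangle,$$
with the usual sign rule, so that odd operators belonging to different edges anticommute. Here $\theta_c$ has weight $1$. For a vertex $p$, put
$$\gamma_p=\sum_{tail(c)=p}\gamma'_c+\sum_{head(c)=p}\gamma''_c,\qquad
f_p=\sum_{tail(c)=p}v_c-\sum_{head(c)=p}v_c.$$
By \eqref{ecliff}, the operators $\gamma_p$ for distinct vertices anticommute, and $\gamma_p^2=f_p$. The linear forms $f_p$ add up to zero, and they are the equations of the cycle space $\cZ$.

When all the bands are cut, there is one circle for each vertex. By Lemma \ref{lchart}, the restriction of $\cK_\eps^\bullet$ to $\A^E$ is thus equivalent to the complex
\begin{equation}\label{ekos}
\Z[x_p: p\neq o]/(x_p^2)\otimes S,\qquad d=\sum_{p\neq o}x_p\gamma_p.
\end{equation}
The element $\prod_{p\neq o}x_p\otimes1$ has $t=0$ and $q=|E|-(|V|-1)=g$, so it has $i=w=0$. Omitting a factor $x_p$ lowers $i$ by $1$ and raises $w$ by $1$. The cohomology of \eqref{ekos} in its top degree $i=0$ is
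\begin{equation}\label{eN}
N=S\Big/\sum_{p\neq o}\gamma_pS.
\end{equation}

\begin{lemma}\label{lnull}
Each $f_p$ acts null-homotopically on \eqref{ekos}.
\end{lemma}

\Proof
We may assume $p\neq o$. Let $\partial_p$ be the operator $x_p\mapsto1\mapsto0$ on the $p$'th tensor factor. Then $x_p\partial_p+\partial_px_p=1$, and $\partial_p$ commutes with the other dots. Since the $\gamma$'s anticommute,
$$d\,\partial_p\gamma_p+\partial_p\gamma_p\,d=\gamma_p^2=f_p.$$
\qed

\section{Proof of the main theorem}\label{sproof}

The idea is to test $\cK^\bullet_\eps$ against ample line bundles and against their inverses. In both cases, the corresponding links are alternating. We begin with two lemmas. Put
$$D(n)=\sum_T\prod_{c\notin T}n_c,$$
where $T$ runs over the spanning trees of $G$.

\begin{lemma}\label{lalt}
If all $n_c>0$, then $\rKh(L(n);\Z)$ is free of rank $D(n)$ and lies on the diagonal $0$. If all $n_c<0$, it is free and lies on the diagonal $g$.
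\end{lemma}

\Proof
We use the spanning tree model \cite{ck,wehrli}. It says that the reduced complex of a connected diagram is homotopy equivalent to a complex with one generator for each resolution consisting of a single circle. That generator has the same value of $t-q/2$ as the reduced generator of the resolution.

For all $n_c>0$, these resolutions correspond to the spanning trees of the graph obtained by subdividing each edge $c$ into $n_c$ edges. There are $D(n)$ of them. Each uses $e$ at exactly $g$ crossings. In $\Theta_1$, the term $e$ contributes $-1/2$ to $t-q/2$, and $I$ contributes $0$. So every generator has $i=t-q/2+g/2=0$, and the differential vanishes. In $\Theta_{-1}$, the contributions are $1/2$ and $0$, which gives the second statement.
\qed

For $F\subseteq E$, let $\Sigma_F\subset\bP$ be the locus where $v_c=\infty$ for $c\in F$ and $v_c\neq\infty$ for $c\notin F$.

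\begin{lemma}\label{lY}
Over any field, the following hold.
\begin{enumerate}
\item $Y\cap\Sigma_F$ is empty unless $F$ is cyclic, in which case it has codimension $b_1(F)$ in $Y$.
\item The polynomial $\chi(\cO_Y(k))$ has leading homogeneous part $D(k)$.
\end{enumerate}
\end{lemma}

\Proof
We may assume the field algebraically closed. If $F$ is not cyclic, some cut of $G$ meets $F$ in a single edge $c$. The equation of that cut expresses $v_c$ on $\cZ$ as a linear combination of coordinates outside $F$. Then $v_c$ is finite at every point of $Y$ where those coordinates are finite, so $Y\cap\Sigma_F=\emptyset$.

Let $F$ be cyclic. Linear relations among the coordinates outside $F$ continue to hold on $Y\cap\Sigma_F$. Hence, this set lies in the projection of $\cZ$ to $\A^{E\smallsetminus F}$, which has dimension $g-b_1(F)$. It is the whole projection: choose $\zeta\in\cZ$ with support exactly $F$, and let $a\ra\infty$ in $a\zeta+\zeta'$, for arbitrary $\zeta'\in\cZ$.

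For (2), the hyperplane classes of the factors have square zero. So for a $g$-element subset $B\subseteq E$, the coefficient of $\prod_{c\in B}k_c$ is the degree of the projection $Y\ra(\PP^1)^B$, and no other monomials of degree $g$ occur. On $\cZ$, this projection is linear. It is an isomorphism if $E\smallsetminus B$ is a spanning tree, and otherwise it is not surjective.
\qed

\noindent
{\bf Proof of Theorem \ref{tmain}:} We drop $\eps$ from the notation, and write $\mathbf{1}=(1,\dots,1)$. Until the last step, we work over a field $\kk$.

\vspace{3mm}
{\bf The complex is a sheaf:} Let $\cH^i$ be the cohomology sheaves of $\cK^\bullet$. By Serre vanishing, for $m\gg0$ the $i$'th hypercohomology group of $\cK^\bullet(m\mathbf{1})$ is $H^0(\cH^i(m\mathbf{1}))$, and it is non-zero whenever $\cH^i\neq0$. By Proposition \ref{psec} and Lemma \ref{lalt}, it vanishes for $i\neq0$. So $\cK^\bullet$ is equivalent to the sheaf $\cK=\cH^0$. Moreover,
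\begin{equation}\label{ehilb}
\dim H^0(\cK(m\mathbf{1}))=D(2m\mathbf{1}+\eps)=2^gD(\mathbf{1})m^g+O(m^{g-1}).
\end{equation}

\vspace{3mm}
{\bf The sheaf is Cohen-Macaulay:} By Serre duality on $\bP$, for $m\gg0$,
$$H^i(\cK(-m\mathbf{1}))^*\cong H^0\bigl(\mathcal{E}xt^{|E|-i}(\cK,\omega_\bP)(m\mathbf{1})\bigr).$$
By Lemma \ref{lalt}, the left-hand side vanishes for $i\neq g$. Hence $\mathcal{E}xt^j(\cK,\omega_\bP)=0$ for $j\neq|E|-g$. This says that $\cK$ is Cohen-Macaulay of pure dimension $g$.

\vspace{3mm}
{\bf The affine part:} We now know that \eqref{ekos} is a resolution of $N$, and that $N$ is the module of sections of $\cK$ over $\A^E$. The Hilbert series of $S$ with respect to weight is $(1-s)^{-|E|}$. So the Hilbert series of $N$ is
$$(1-s)^{|V|-1}(1-s)^{-|E|}=\frac{(1+s)^g}{(1-s^2)^g}.$$
By Lemma \ref{lnull}, $N$ is a module over $\kk[\cZ]$, a polynomial ring on $g$ generators of weight $2$. It is graded and Cohen-Macaulay of dimension $g$, so it is free. A homogeneous basis has generating function $(1+s)^g$. This proves (3).

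\vspace{3mm}
{\bf There is nothing else at infinity:} By the previous step, $Y$ is a component of the support of $\cK$, with multiplicity $2^g$. By Lemma \ref{lY}(2), it accounts for the entire leading term of \eqref{ehilb}. Any other $g$-dimensional component would make an additional positive contribution, so there is none. Since $\cK$ is Cohen-Macaulay of pure dimension $g$, its only associated point is then the generic point of $Y$. The ideal of $Y$ annihilates $\cK$ at that point, and hence everywhere. This proves (2).

\vspace{3mm}
{\bf Integral coefficients:} Now let $\cH^i$ denote the cohomology sheaves over $\Z$. For each prime $\ell$, the complex $\cK^\bullet/\ell$ has cohomology only in degree $0$. The long exact sequence for multiplication by $\ell$ shows that $\cH^i/\ell=0$ for $i\neq0$, and that $\cH^0$ has no $\ell$-torsion. Every closed point of $\bP_\Z$ has positive residue characteristic, so $\cH^i=0$ for $i\neq0$. Thus $\cK^\bullet$ is equivalent to a sheaf $\cK$ which is flat over $\Z$. Then $\cK^\bullet\otimes R\simeq\cK\otimes R$ for every $R$, and (1) follows from Proposition \ref{psec}.
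\qed

\noindent
{\bf Proof of Theorem \ref{tspec}:} The formula for global sections is part of Proposition \ref{psec}. The chain complex of $\cX_\eps$ is $\sD(\cP_{\eps_c})$. By \ref{sgrad}, it is an extension of two copies of $\cK_\eps^\bullet\simeq\cK_\eps$, placed on the diagonals $0$ and $1$. It is therefore equivalent to the two-term complex given by the connecting map
\begin{equation}\label{ePhi}
\Phi:\cK_\eps\ra\cK_\eps.
\end{equation}
\qed

\noindent
{\bf Remark:} Over $\A^E$, the unreduced complex is obtained from \eqref{ekos} by adjoining $x_o$ and adding $x_o\gamma_o$ to the differential. Hence, $\Phi$ acts on $N$ as $\gamma_o$. In particular, it raises weight by $1$, and $\Phi^2=f_o=0$ on $N$.

\begin{corollary}\label{calt}
Let $L=L(n)$ with all $n_c=\pm1$, and let $m$ be the number of edges with $n_c=-1$. Then $M(L)$ is the homotopy limit of a finite diagram of shifted Khovanov spectra of alternating links. Moreover, the $i$'th diagonal of $\rKh(L;\Z)$ is the $i$'th cohomology group of a complex $C^0\ra\dots\ra C^m$, whose terms are sums of reduced Khovanov homology groups of those alternating links.
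\end{corollary}

\Proof
By Lemma \ref{lsquare}, $\lambda\Theta_{-1}$ is the pullback of $\Theta_1\ra\Theta_3\leftarrow\lambda\Theta_1$. Substitute this at each negative edge, and use that $\sD$ preserves pullbacks in each variable. The links which occur are the $L(n')$ with $n'\in\{1,3\}^E$, and they are alternating. Similarly, applying \eqref{eeuler} at each negative edge gives a resolution of the relevant twist of $\cK_{\mathbf{1}}$, of length $m$, by sums of sheaves $\cK_{\mathbf{1}}(k)$ with all $k_c\geq0$. These have no higher cohomology, by Lemma \ref{lalt}.
\qed

\section{Growth and width}\label{sapp}

In this section, we work over a fixed field $\kk$. There are only finitely many choices of $\eps$, so we may fix one and write $\cK=\cK_\eps$. For a coherent sheaf $\cF$, let $h(\cF)=\sum_i\dim H^i(\cF)$. We recall a standard estimate (cf. \cite{kur}).

\begin{lemma}\label{lgrow}
If the support of a coherent sheaf $\cF$ on $\bP$ has dimension at most $d$, then $h(\cF(k))=O((1+|k|)^d)$, uniformly in $k\in\Z^E$.
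\end{lemma}

\Proof
We may assume $\kk$ infinite. The case $d=0$ is clear. A general point of the $c$'th factor of $\bP$ defines a divisor which contains no associated point of $\cF$. The restriction $\cF'$ of $\cF$ to this divisor has support of dimension at most $d-1$. Lowering $k_c$ by $1$ changes $h(\cF(k))$ by at most $h(\cF'(k))$. Pass from $0$ to $k$ in $|k|$ such steps, and use induction on $d$.
\qed

\noindent
{\bf Proof of Theorem \ref{tasym}:} Choose a homogeneous basis of $N$. Let $z$ be the product of the coordinates $z_0$ of all the factors. It is a section of $\cO(\mathbf{1})$ of weight $0$, whose non-vanishing locus is $\A^E$. For $m$ large, $z^m$ times each basis element extends to a section of $\cK(m\mathbf{1})$. We obtain equivariant injections
$$\cK\longleftarrow\cO_Y(-m\mathbf{1})\otimes U\xrightarrow{\ z^m\ }\cO_Y\otimes U,$$
where $U$ is a graded vector space with generating function $(1+s)^g$. Both are isomorphisms over $\cZ$, so their cokernels have support of dimension at most $g-1$. Twist by $\cO(k)$, and apply the long exact cohomology sequences, weight by weight. Lemma \ref{lgrow} and Theorem \ref{tmain}(1) give the first statement.

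For the second, we show that $\Phi$ is generically exact. Write $\{\ ,\ \}$ for the anticommutator. Since $g\geq1$, there is an edge $c$ such that $v_c$ does not vanish identically on $\cZ$. By \eqref{ecliff}, $\{\gamma_c',\gamma_p\}$ is $2v_c$ if $p$ is the tail of $c$, and is $0$ otherwise. For an edge $b$ which is not a loop, $\{\theta_b^*,\gamma_p\}$ is $\pm1$ if $p$ is an end of $b$, and is $0$ otherwise. So we may choose signs in
$$\eta=\gamma_c'+2v_c\sum_b\pm\theta_b^*,$$
where $b$ runs along a path from the tail of $c$ to $o$, in such a way that
$$\{\eta,\gamma_p\}=0\ \text{ for }p\neq o,\qquad\{\eta,\gamma_o\}=\pm2v_c.$$
Then $\eta$ acts on $N$, and $\{\eta,\Phi\}=\pm2v_c$. As $2\neq0$ in $\kk$, the kernel and the image of $\Phi$ coincide at the generic point of $Y$. Its kernel and cokernel therefore have rank $2^{g-1}$.

For $m$ large, choose sections of $\cK(m\mathbf{1})$ which lie in the kernel and form a generic basis of it. Choose further sections which give a generic basis of the cokernel. These define a chain map to \eqref{ePhi} from the complex with $\cO_Y(-m\mathbf{1})^{2^{g-1}}$ in each of the degrees $0$ and $1$ and with zero differential. The cohomology sheaves of its cone have support of dimension at most $g-1$. We conclude as before.
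\qed

\subsection{The lowest diagonal}\label{slow}
The numbers $h^0(k)$ have an elementary meaning. Let $F$ be a circuit, and let $\zeta_F\in\cZ$ be the corresponding cycle. Consider the open subset of $Y$ where all the coordinates outside $F$ are finite. It is isomorphic to $\PP^1\times\A^{g-1}$. The first factor is the direction of $\zeta_F$, and $\cO(k)$ has degree $k_F=\sum_{c\in F}k_c$ on it. By Lemma \ref{lY}(1), these open sets cover $Y$ up to codimension $2$.

Hence, the sections of $\cO(k)$ on the normalization of $Y$ are the polynomials on $\cZ$ which have degree at most $k_F$ in the direction $\zeta_F$, for every circuit $F$. By Lemma \ref{lgrow}, passing to the normalization affects only the error term. So, to leading order, the diagonal $0$ of $\rKh(L(2k+\eps))$ has $2^g$ times the dimension of this space of polynomials.

\subsection{Example:}
Let $G$ consist of two vertices joined by three edges, so that the $L(n)$ are the $3$-strand pretzel links. Then $g=2$, and $Y$ is the normal surface $v_1+v_2+v_3=0$, of degree $(1,1,1)$. Take $k=(a,b,-d)$ with $0<d\leq a,b$. By \ref{slow} and the Koszul resolution of $\cO_Y$,
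$$h^0(k)=(a-d+1)(b-d+1),\qquad h^1(k)=d^2-d,\qquad h^2(k)=0.$$
Theorem \ref{tasym} gives the dimensions $(n_1+n_3)(n_2+n_3)$ on the diagonal $0$ and $n_3^2$ on the diagonal $1$, up to a linear error. This agrees with Manion's calculation \cite{manion}.

\vspace{3mm}
\noindent
{\bf Proof of Theorem \ref{twidth}:} For $F\subseteq E$, let $W_F\subset\bP$ be the affine open set where $v_c\neq0$ for $c\in F$ and $v_c\neq\infty$ for $c\notin F$. It contains $\Sigma_F$ as a closed subset. Apply, in each factor, the local cohomology triangle of the decomposition $\PP^1=\A^1\amalg\{\infty\}$. By excision, $R\Gamma(\cK(k))$ acquires a finite equivariant filtration with subquotients
$$C_F(k)=R\Gamma_{\Sigma_F}(W_F,\cK(k)),\qquad F\subseteq E.$$
These have the following properties.

First, $\cO(k)$ is trivialized on $W_F$ by a section of weight $2k_F$. So $C_F(k)$ is $C_F(0)$ with its weights raised by $2k_F$.

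Second, the weights in the cohomology of $C_F(0)$ are bounded below. Indeed, $\cK^\bullet$ is a bounded complex of finite sums of line bundles. For each of them, the local cohomology is spanned by the monomials in the $v_c$ whose exponents exceed certain fixed bounds.

Third, $C_F(0)$ is acyclic unless $F$ is cyclic, by Lemma \ref{lY}(1). If $F$ is cyclic, then $Y\cap\Sigma_F$ has codimension $b_1(F)$ in $Y$. Since $\cK$ is a maximal Cohen-Macaulay sheaf on $Y$, its first non-vanishing local cohomology along this set occurs in degree exactly $b_1(F)$. Fix a weight $w_F$ in which $H^{b_1(F)}(C_F(0))\neq0$.

Now let $n=2k+\eps$, and suppose that $n_{F'}\geq n_F+C$ for all other cyclic sets $F'$. Then $2k_{F'}\geq2k_F+C-|E|$. For $C$ large, independently of $k$, all the complexes $C_{F'}(k)$ with $F'\neq F$ are acyclic in weight $w_F+2k_F$. In that weight, $R\Gamma(\cK(k))\simeq C_F(k)$. Hence $H^{b_1(F)}(\cK(k))\neq0$, which proves (1).

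The link $L(-n)$ is the mirror image of $L(n)$. With our normalization, its reduced complex is the dual one, with $t$ and $q$ negated. This exchanges the diagonals $i$ and $g-i$, so (2) follows from (1).
\qed

\subsection{Remark:}
Suppose that $G$ is $3$-edge-connected, that $n_F>0$ for every circuit $F$, and that $n_c<0$ for some edge $c$. The face boundaries of a bridgeless plane graph decompose into circuits, and they cover each edge twice. So every non-empty cyclic set has positive sum, and the minimum of $n_F$ is attained at $F=\emptyset$. The maximum is not attained at $E$, because $E\smallsetminus\{c\}$ is cyclic.

Consequently, for such $n$ outside a bounded neighborhood of finitely many hyperplanes, Theorem \ref{twidth} gives homology on the diagonal $0$ and on a positive diagonal. The link $L(n)$ is then not thin, and by \cite{mo} it is not quasi-alternating. The pretzel links of the above example are the simplest case.

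\end{document}
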